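\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hp}{\mathfrak{p}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{Homotopy classes and smooth approximation\\ for maps of finite Faddeev--Skyrme energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $W^{1,2}$ map from a closed $n$-manifold to any closed manifold has a homotopy class as soon as its $2\times2$ minors lie in $L^{n/2}$. Both exponents are optimal. For maps $M^3\to S^2$ the class is computed by the Pontrjagin--Hopf invariants of Auckly and Kapitanski, which therefore extend from minors in $L^2$ to minors in $L^{3/2}$. We also prove that Skyrme charges are integers for every compact Lie group, and that finite energy maps on $M^3$ are $W^{1,2}$ limits of smooth maps whose minors converge in $L^{3/2}$. Minimizers exist in every homotopy class, for every closed target.
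\end{abstract}

\section{Introduction}

To minimize an energy in a homotopy class one must know what the class of a finite energy map is, and that it survives weak limits. Neither point is evident for the energy
\begin{equation}\label{energy}
E(u)=\int_M|du|^2+|du\wedge du|^2
\end{equation}
of the Skyrme and Faddeev models on a $3$-manifold. Finite energy maps need not have vanishing mean oscillation, so the theory of Brezis and Nirenberg \cite{BN} does not apply. White's theory \cite{Wh} sees at most their restriction to the $2$-skeleton.

For the target $S^2$ the problem was solved by Auckly and Kapitanski \cite{AK}. They defined Pontrjagin's primary invariant for finite energy maps and proved that the integral giving the secondary invariant is an integer. Guerra, Lamy and Zemas \cite{GLZ} recently gave a shorter proof of integrality on $S^3$, for the same class of maps. For the target $S^3$, integrality of the degree is due to Esteban and M\"uller \cite{EM}, and it persists for minors in $L^{3/2}$ \cite{MQY,Ham}. For other Lie groups, minimizers were found in \cite{AK1} in sectors labelled by integrals whose integrality is left open in \cite{AK}. Koshkin \cite{K}, working in a restricted class of finite energy maps, found minimizers in generalized homotopy sectors for symmetric spaces, and in $2$-homotopy sectors for other homogeneous spaces. Smooth approximation of finite energy maps is posed as an open problem in \cite{AK} and \cite{GHY}.

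These works start from a formula for an invariant. We construct the homotopy class first and derive the formulas afterwards. Our main result, Theorem \ref{main}, applies to all closed manifolds $M^n$ and $N$. It assigns an element $[u]\in[M,N]$ to every map with
\[
du\in L^2,\qquad du\wedge du\in L^{n/2},
\]
and shows that $[u]$ is stable under weak convergence as long as the minors do not concentrate. Neither exponent can be lowered, even for maps $S^3\to S^2$. For homogeneous targets it is enough to control the commutator terms used in \cite{AK1,K}, which in general do not bound all the minors.

Three further theorems identify this class when $n=3$. Theorem \ref{hopf} shows that for $N=S^2$ it is given by the invariants of \cite{AK}, now for minors in $L^{3/2}$. Theorem \ref{lie} settles the integrality question for Lie groups. Theorem \ref{approx} approximates every map of finite energy (\ref{energy}) by smooth maps, in a topology strong enough to carry the homotopy class. On surfaces the approximation holds in the full energy norm. In dimension three we obtain convergence of the minors in $L^{3/2}$, and convergence in $L^2$ remains open.

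The main idea is that a surface of small area misses the codimension two skeleton of some cubical grid, and that complements of such skeleta are aspherical, as are their intersections. A map with small areas on a $2$-skeleton therefore has a preferred extension to all higher cells.

Section \ref{rev} fixes notation and gives the examples that show sharpness. Section \ref{extension} constructs the preferred extension, and Section \ref{class} applies it to Sobolev maps. Integrality is treated in Section \ref{integ}, approximation in Section \ref{smooth}, and minimization in Section \ref{concl}.

\tableofcontents

\section{Review and examples}\label{rev}

\subsection{Spaces and functionals}

Throughout, $M\subset\R^l$ and $N\subset\R^m$ are closed connected submanifolds, with $n=\dim M\ge2$ and $m\ge 2$. The nearest point projections are $\Pi_M$ and $\Pi_N$. We write $\Mx g$ for the Hardy--Littlewood maximal function, and $du\wedge du$ for the list of forms $du^a\wedge du^b$, $a<b$. For $1\le p,q<\infty$ let
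\[
\A^{p,q}(M,N)=\{u\in W^{1,p}(M,N):\ du\wedge du\in L^q\},
\]
with the distance $\|u-v\|_{W^{1,p}}+\|du\wedge du-dv\wedge dv\|_{L^q}$. The maps of finite energy (\ref{energy}) form $\A^{2,2}$.

We treat two kinds of quartic term together. Each is $|u^*\Omega|^2$ for a vector-valued $2$-form $\Omega$ on $N$.

\medskip\noindent{\bf (R)} $N$ is arbitrary and $\Omega=(dy^a\wedge dy^b)_{a<b}$, so that $u^*\Omega=du\wedge du$.

\medskip\noindent{\bf (H)} $N=G/H$, where $G\subset U(d)$ is a compact group with a bi-invariant metric. We embed $N$ equivariantly in an orthogonal representation of $G$. Following \cite{K}, let $\omega^\perp$ be the $\mathfrak g$-valued form on $N$ induced by $g\,{\rm pr}_{\mathfrak h^\perp}(g^{-1}dg)\,g^{-1}$, and set $\Omega=\omega^\perp\wedge\omega^\perp$. For $N=G$ we have $\omega^\perp=dg\,g^{-1}$, and $|u^*\Omega|=|u^{-1}du\wedge u^{-1}du|$ gives the Skyrme term of \cite{AK}.

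\medskip
In case (H), $\omega^\perp(X)\cdot y=X$ for $X\in T_yN$. The Maurer--Cartan equation gives
\begin{equation}\label{MC}
d\omega^\perp=\Omega+{\rm pr}_{\mathfrak h_y}\Omega,
\end{equation}
where $\mathfrak h_y$ is the isotropy algebra at $y$. In both cases we put
\[
\mm_u(\rho)=\sup_{x\in M,\ r\le\rho}r^{2-n}\int_{B(x,r)}|u^*\Omega|,\qquad
\mathcal V=\{u\in W^{1,2}(M,N):\ \lim_{\rho\to0}\mm_u(\rho)=0\}.
\]
By H\"older's inequality, $\mathcal V$ contains every $W^{1,2}$ map with $u^*\Omega\in L^{n/2}$.

\subsection{$S^2$-valued maps}

We use the conventions of \cite{AK}. The unit quaternions form $S^3$, the imaginary ones among them form $S^2$, and $\omega_3$ and $\omega$ are the volume forms of total mass one. The Hopf map is $\hp(q)=q^{-1}{\bf i}q$. The form $\theta=\frac1{2\pi}\langle dq\,q^{-1},{\bf i}\rangle$ satisfies $d\theta=\hp^*\omega$ and $\theta\wedge d\theta=\omega_3$.

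Let $M^3$ be oriented and let $\mu$ generate $H^2(S^2;\mathbb Z)$. Two smooth maps have the same primary invariant, $\vp^*\mu=\psi^*\mu$, exactly when $\vp=\Phi\psi\Phi^{-1}$ for a smooth $\Phi:M\to S^3$. Their secondary invariant is then $\deg\Phi$, taken modulo twice the divisibility of $\psi^*\mu$ \cite{AK2}. On $S^3$ the only invariant is the Hopf integral $\int\xi\wedge d\xi$, where $d\xi=\vp^*\omega$.

\subsection{Sample maps}

\noindent{\bf Example 1.} Take an essential map $S^n\to N$ that is constant outside a ball, and shrink the ball by a factor $t$. The integrals of $|du|^p$ and $|du\wedge du|^q$ are $O(t^{n-p})$ and $O(t^{n-2q})$. So if $p<n$ and $q<n/2$, essential maps converge to a constant in $\A^{p,q}$.

\medskip\noindent{\bf Example 2.} In terms of height and longitude on $S^2$, let $S_t(z,\vartheta)=(t(z+1)-1,\vartheta)$ for $0\le t\le1$. Then $S_t^*\omega=t\omega$ and $|dS_t|\le C\sqrt{t/(1-z)}$. Let $u$ be an essential submersion onto $S^2$, such as $\hp$ or the projection of $S^2\times T^{n-2}$. For every $p<2$ and every $q$, the maps $S_t\circ u$ form a continuous path in $\A^{p,q}$ from a constant to $u$. The Hopf integral of $S_t\circ\hp$ is $t^2$.

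\medskip\noindent{\bf Example 3.} Let $\Phi:S^3\to S^3$ fix one hemisphere and push the other along meridians to the equator, as in \cite[Example 6]{AK}. Then $\hp\circ\Phi\in\A^{p,q}$ for all $p<3$ and $q<3/2$. Its Hopf integral, computed with $\xi=\Phi^*\theta$, is $1/2$.

\section{Extension from the two-skeleton}\label{extension}

Simplicial complexes are finite and are realized by barycentric coordinates $t=(t_i)$. A map or form on a complex is smooth if it is smooth on each closed simplex and compatible with restriction to faces. Such data extend smoothly to the ambient space. This section proves the following statement.

\begin{proposition}\label{ext}
For every $D$ there is $\ve_1>0$ with the following property. Let $\dim K\le D$, and call a smooth map $f:K^{(2)}\to N$ {\em small} if $\int_\tau|f^*\Omega|<\ve_1$ for every triangle $\tau$. Each small map determines a class $\ext(f)\in[K,N]$ such that:
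\begin{enumerate}
\item[(i)] $\ext(f)$ extends the class of $f$, and $\ext$ commutes with restriction to subcomplexes.
\item[(ii)] If $f$ is the restriction of a map $K\to N$ that is $\ve_1$-Lipschitz on each simplex, then $\ext(f)$ is the class of that map. In case {\rm(R)}, continuity and oscillation at most $2\ve_1$ on each simplex suffice.
\item[(iii)] If $f_k$ and $f_k'$ are small and bounded in $W^{1,2}(K^{(1)})$, and $f_k-f'_k\to0$ uniformly on $K^{(1)}$, then $\ext(f_k)=\ext(f_k')$ for large $k$.
\end{enumerate}
\end{proposition}

Smallness places no bound on the lengths of the images of edges.

\subsection{Arbitrary targets}

Fix $\delta_0$ so that $\Pi_N$ is smooth on the $4m\delta_0$-neighborhood of $N$. A {\em grid} $\Gamma$ of mesh $\delta$ is a translate of the family of hyperplanes $y^a\in\delta\mathbb Z$, $1\le a\le m$. For $\delta\le\delta_0$, let $X(\Gamma)$ be the union of its open cells of dimensions $m$ and $m-1$ whose distance from $N$ is less than $\delta$. This set is open. It contains every point of $N$ outside the codimension two skeleton. A compact subset of $X(\Gamma)$ stays in $X(\Gamma)$ when the grid is translated slightly.

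Averaging over grids goes back to Federer and Fleming \cite{FF}; see \cite{Gu2} for its use with area-contracting maps. We need to use several grids at once.

\begin{lemma}\label{asph}
Let $\Gamma_1,\dots,\Gamma_k$ be grids, no two of which share a hyperplane, and let $R$ be a bounded open coordinate box. Every component of $X=R\cap\bigcap_iX(\Gamma_i)$ is aspherical.
\end{lemma}

\pf The hyperplanes of all the grids cut $R$ into product cells, and $X$ is an open union of such cells. It therefore deformation retracts onto the dual cube complex, which has one $j$-cube for each cell of codimension $j$ in $X$. By Gromov's criterion, a finite cube complex whose vertex links are flag complexes is nonpositively curved, and hence has aspherical components \cite[II.5.20 and II.4.1]{BH}.

To check the flag condition, take an $m$-cell $c\subset X$ and facets $c_1,\dots,c_j\subset X$ of $c$, any two of which meet along a codimension two cell in $X$. Their hyperplanes have different directions. They also belong to different grids, because $X(\Gamma_i)$ misses the intersection of any two hyperplanes of $\Gamma_i$. Let $c'$ be their common face of codimension $j$. For each $i$, the open cell of $\Gamma_i$ that contains $c'$ also contains one of $c,c_1,\dots,c_j$. So $c'\subset X(\Gamma_i)$ for all $i$, as required. \eop

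We combine this with the usual carrier principle, which is proved by induction over cells of dimension at least three. Suppose that each closed cell $\sigma$ of a polyhedral complex $Z$ is assigned a set $X_\sigma$ with aspherical components, that $X_\sigma\subset X_\tau$ for $\sigma\subset\tau$, and that $f(\sigma^{(2)})\subset X_\sigma$. Then $f$ has an extension $v$ to $Z$ with $v(\sigma)\subset X_\sigma$, and any two such extensions are homotopic relative to $Z^{(2)}$.

\medskip\noindent{\bf Proof of Proposition \ref{ext} in case (R).}
Let $Z$ be $K$ or $K\times[0,1]$, and let $f:Z^{(2)}\to N$ be Lipschitz, with area less than $\ve$ on each $2$-cell. Call an extension $v:Z\to\R^m$ {\em thin} if it sends each closed cell $\sigma$ into $X(\Gamma_\sigma)$ for some grid $\Gamma_\sigma$.

The projection of $f(\sigma^{(2)})$ to each coordinate plane has measure at most $C\ve$. Thus a randomly translated grid of mesh $\delta$ has probability at most $C\ve/\delta^2$ of meeting $f(\sigma^{(2)})$ in its codimension two skeleton. If $C\ve<\delta^2\le\delta_0^2$, we can choose $\Gamma_\sigma$ with $f(\sigma^{(2)})\subset X(\Gamma_\sigma)$. After small translations, no two of these grids share a hyperplane. The carriers
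\[
X_\sigma=\bigcap_{\tau\supset\sigma}X(\Gamma_\tau)
\]
then produce a thin extension.

Let $v$ and $v'$ be any two thin extensions. Translate their grids slightly so that no hyperplane is shared, and form the carriers $X_\sigma$ and $X'_\sigma$. By Lemma \ref{asph} there is a third extension carried by $X_\sigma\cap X_\sigma'$. It is homotopic to both $v$ and $v'$ relative to $Z^{(2)}$. We may therefore define $\ext(f)=[\Pi_N\circ v]$.

Property (i) is clear. For (ii), intersect $X_\sigma$ with the bounding box of the image of $\sigma$ under the given map, enlarged by $\ve_1$. This yields a thin extension within $C\ve_1$ of that map. For (iii), join $f_k$ to $f_k'$ on $K^{(1)}\times[0,1]$ by $\Pi_N((1-s)f_k+sf_k')$. The area of this homotopy tends to zero. For large $k$ there is then a thin extension to $K\times[0,1]$, and it restricts to thin extensions at both ends. \eop

\begin{remark}\label{nonsurj}
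Let $N=S^2$. An extension $v:K\to S^2$ of a small map that omits a point $y_\tau$ on each simplex $\tau$ is homotopic, relative to $K^{(2)}$, to a thin extension with values in $S^2$. Indeed, proper open subsets of $S^2$ have aspherical components. So one can use the carriers $S^2\setminus\{y_\tau:\tau\supset\sigma\}$ and their intersections with $X_\sigma$.
\end{remark}

\subsection{Homogeneous targets}

In case (H) the areas may be large, and we use holonomy instead. The construction is in the spirit of L\"uscher's topological charge for lattice gauge fields \cite{Lu}.

\medskip\noindent{\bf Proof of Proposition \ref{ext} in case (H).}
Put $A=f^*\omega^\perp$. For $0\le s\le1$, let $U_{ij}(s)\in G$ be the parallel transport of $d-sA$ along the edge from $j$ to $i$, and let $U_{ii}=1$. Then $U_{ij}(0)=1$ and $U_{ij}(1)f(j)=f(i)$. By (\ref{MC}) the curvature is bounded by $C|f^*\Omega|$. The holonomy around a triangle differs from $1$ by at most the integral of the norm of the curvature, so
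\begin{equation}\label{defect}
|U_{ij}U_{jk}-U_{ik}|\le C\int_{[ijk]}|f^*\Omega|.
\end{equation}
Let $\beta\in(0,C\ve_1]$ bound all these defects.

Fix a small $\eta>0$ depending only on $G$ and $N$. A {\em frame} is a family of continuous maps $g_i(t,s)\in G$, defined for $t_i>0$ and $0\le s\le1$, with $g_i(t,0)=1$ and with {\em error} $\sup|g_i-U_{ij}g_j|$ at most $\eta$. We let $\ext(f)$ be the class of
\begin{equation}\label{glue}
v(t)=\Pi_N\Big(\sum_it_i\,g_i(t,1)^{-1}f(i)\Big).
\end{equation}
The points being averaged are within $C\eta$ of one another, so $v$ is defined.

To construct a frame we use the nearest point projection $\Pi_G$ of matrices onto $G$. It commutes with multiplication by $G$ and is $2$-Lipschitz near $G$. Divide $[0,1]$ into intervals $[s_0,s_1]$ on which each $U_{ij}$ varies by at most $\beta$. Suppose the $g_i$ are defined up to $s_0$, with error at most $2\beta$ at $s_0$. The matrices
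\[
\bar g_i(t)=\sum_jt_jU_{ij}(s_1)g_j(t,s_0)
\]
are within $3\beta$ of $g_i(t,s_0)$, and $|\bar g_i-U_{ik}(s_1)\bar g_k|\le\beta$. On $[s_0,s_1]$, interpolate linearly from $g_i(t,s_0)$ to $\bar g_i(t)$ and apply $\Pi_G$. The error is at most $15\beta$ on the interval and is again at most $2\beta$ at $s_1$. So a frame with error at most $15\beta\le\eta/2$ exists if $\ve_1$ is small.

If $g'$ is a second frame, then $c(t,s)=\Pi_G(\sum t_i\,(g'_i)^{-1}g_i)$ is defined and equals $1$ at $s=0$. Moreover $c(t,1)v(t)$ is within $C\eta$ of $v'(t)$. Thus $v\simeq v'$.

Frames restrict to subcomplexes. On $K^{(2)}$, parallel transport along the segment from $t$ to $i$ is a frame, and it gives $v=f$. This proves (i). For (ii), take $g_i=1$. For (iii) we may pass to a subsequence along which $f_k$ and $f_k'$ converge on the edges, uniformly and weakly in $W^{1,2}$, to a common limit. The forms $A_k$ and $A_k'$ then have the same weak $L^2$ limit. By the transport equation and the Arzel\`a--Ascoli theorem, their transports have the same limit, uniformly in $s$. For large $k$, a frame for $f_k$ with error at most $\eta/2$ is thus a frame for $f'_k$, and the two maps (\ref{glue}) are uniformly close. \eop

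\section{The homotopy class}\label{class}

We restrict Sobolev maps to generic skeleta, as in White \cite{Wh} and Hang--Lin \cite{HL}. Since every triangle has to be small, the vertices are chosen independently.

\subsection{Generic skeleta}

For nearby points of $M$ let $[x_0\dots x_k](t)=\Pi_M(\sum t_ix_i)$. Let $k\le2$, and let the $x_i$ be independent and uniformly distributed in balls of radius comparable to $r$ inside $B(x,Cr)$, where $r\le r_0(M)$. For each $t$ and each Borel function $g\ge0$,
\begin{equation}\label{avg}
{\bf E}\,g([x_0\dots x_k](t))\le Cg_r(x),\qquad g_r(x):=r^{-n}\int_{B(x,Cr)}g\le C\Mx g(x).
\end{equation}
Indeed, some $t_i$ is at least $1/3$, and the dependence on that $x_i$ is uniformly bilipschitz. We allow the constant in the definition of $g_r$ to increase from line to line.

\begin{lemma}\label{generic}
Let $u\in W^{1,2}(M,N)$. There are mollifications $u_j$ of $u$ such that almost every triple $(x,y,z)$ of nearby points is {\em generic} in the following sense. The maps $\Pi_Nu_j\circ[xyz]$ are defined for large $j$. They converge to $u\circ[xyz]$ at the vertices, and in $W^{1,2}$ on the triangle and on its edges. The derivatives of the limit are given by the chain rule.
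\end{lemma}

\pf The mollifications $u_\epsilon$ converge to $u$ in $W^{1,2}$, and Poincar\'e's inequality gives ${\rm dist}(u_\epsilon(x),N)^2\le C\epsilon^{2-n}\int_{B(x,\epsilon)}|du|^2$. Let $Y_\epsilon$ be the set where this distance is at least $\delta_0$. A maximal disjoint family of $\epsilon$-balls centered in $Y_\epsilon$ has a union $U$ with $|U|\le C\epsilon^2\int_U|du|^2$. Hence $|U|\to0$, and then $|U|=o(\epsilon^2)$. So the $\epsilon$-neighborhood of $Y_\epsilon$ has volume $o(\epsilon^2)$.

A triangle that meets $Y_\epsilon$ lies in this neighborhood for a set of parameters of measure at least $c\epsilon^2$. By (\ref{avg}), this event has probability $o(1)$. Choose $\epsilon_j$ so that these probabilities and the norms $\|u_{\epsilon_j}-u\|_{W^{1,2}}$ are summable. The Borel--Cantelli lemma and (\ref{avg}) give the result. \eop

\begin{lemma}\label{select}
Let $X_\alpha\ge0$ be integrable functions of finitely many independent random variables. Suppose that each function depends on at most three variables, and that each variable occurs in at most $J$ functions. With positive probability, $X_\alpha\le(2J)^3{\bf E}X_\alpha$ for all $\alpha$.
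\end{lemma}

\pf Reveal the variables one at a time. Each step changes at most $J$ conditional expectations. By Markov's inequality, with probability at least $1/2$ none of them grows by a factor larger than $2J$. \eop

Let $\{v_i\}$ be a maximal $r$-separated subset of $M$, and let $K$ be the nerve of the balls $B(v_i,2r)$. The degrees of its vertices are bounded independently of $r$. Choose smooth $\chi_i\ge0$ supported in these balls, with $\sum\chi_i^2=1$ and $|d\chi_i|\le C/r$. The functions $\lambda_i=\chi_i^2$ define a map $\lambda:M\to K$.

A {\em configuration} at scale $r$ is a choice of points $x_i\in B(v_i,r)$. It defines
\[
\iota:K\to M,\qquad \iota(t)=\Pi_M\Big(\sum t_ix_i\Big).
\]
The map $\iota\circ\lambda$ is within $Cr$ of the identity, and so is homotopic to it.

Given $u\in\mathcal V$, let $a(x,y,z)=\int|(u\circ[xyz])^*\Omega|$ for generic triples, and let $a=\infty$ otherwise. Fix a small $\ve_2>0$. A configuration is {\em good} if, for all triangles $ijk$, edges $ij$ and vertices $i$ of $K$, the means of
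\[
a(x_i,x_j,x_k),\qquad a(x_i,x_j,z),\qquad a(x_i,z,z')
\]
over $z,z'\in B(v_i,5r)$ are less than $\ve_2$. It is {\em adapted} to $g\ge0$ if the mean of $g\circ\iota$ over each edge and each triangle at the vertex $i$ is at most $Cg_r(v_i)$.

By (\ref{avg}) and Lemma \ref{select}, there is a set of configurations of positive measure for which all the above means of $a$ are at most $C\mm_u(Cr)$. These configurations are good if
\begin{equation}\label{scale}
r\le r_0,\qquad\mm_u(Cr)\le\ve_3,
\end{equation}
where $\ve_3=\ve_3(M,N,\Omega)$ is small. We can require at the same time that they be good for a second map, adapted to a fixed number of integrable functions, and outside any given null set.

\subsection{Definition and stability}

For a good configuration, the maps $f_j=\Pi_Nu_j\circ\iota$ on $K^{(2)}$ are small when $j$ is large. By Proposition \ref{ext}(iii), $\ext(f_j)$ is eventually constant. Any other smooth sequence that converges to $u\circ\iota$ in $W^{1,2}$ on edges and triangles gives the same value. We define
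\[
[u]=\ext(f_j)\circ\lambda\in[M,N],\qquad j\text{ large}.
\]

\begin{theorem}\label{main}
In either case {\rm(R)} or {\rm(H)}, the class $[u]$ of a map $u\in\mathcal V$ is the same for all good configurations at all scales satisfying (\ref{scale}). It has the following properties.
\begin{enumerate}
\item[(a)] If $u$ is smooth, or merely continuous in case {\rm(R)}, then $[u]$ is its usual homotopy class.
\item[(b)] If $u_k\rightharpoonup u$ weakly in $W^{1,2}$ and $\sup_k\mm_{u_k}(\rho)\to0$ as $\rho\to0$, then $[u_k]=[u]$ for large $k$.
\item[(c)] In case {\rm(R)}, $[h\circ u]=h\circ[u]$ for every smooth map $h:N\to N'$ of closed manifolds. In particular, $[u]$ does not depend on the embedding of $N$.
\end{enumerate}
\end{theorem}

\pf Take good configurations on nerves $K$ and $K'$, at scales $r$ and $r'\in[r/2,r]$. Let $K''$ be a third nerve, at scale $r/2$, with a random configuration. Let $Z$ be the nerve of the balls of $K$ and $K''$ taken together, and define $Z'$ from $K'$ and $K''$ in the same way. We take $D$ in Proposition \ref{ext} to bound the dimension of all such nerves.

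By goodness and (\ref{avg}), the expectation of $a$ on each triangle of $Z$ or $Z'$ is at most $C(\ve_2+\ve_3)$. If $\ve_2$ and $\ve_3$ are small, Lemma \ref{select} gives a generic configuration on $K''$ for which $a<\ve_1$ on all these triangles. The maps $\lambda$ and $\lambda''$ are linearly homotopic in $Z$. By Proposition \ref{ext}(i), $K$ and $K''$ therefore define the same class. So do $K'$ and $K''$. Any two scales are joined by finitely many such steps.

For (a), take $r$ small and use Proposition \ref{ext}(ii) together with $\iota\circ\lambda\simeq{\rm id}$.

For (b), fix one $r$ satisfying (\ref{scale}) for $u$ and all the $u_k$. Choose $\iota_k$ good for $u$ and $u_k$, and adapted to $|du|^2+|du_k|^2$ and to $|u_k-u|^2$. On the edges of the fixed complex $K$, the maps $u\circ\iota_k$ and $u_k\circ\iota_k$ are bounded in $W^{1,2}$. Their difference tends to zero in $L^2$, and hence uniformly. Apply Proposition \ref{ext}(iii) to sufficiently close smooth approximations of these maps.

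For (c), regard $(f_j,h\circ f_j)$ as a map into the graph of $h$ in $\R^{m+m'}$. By taking $r$ small we make its areas as small as we like. It then has a thin extension $(v,v')$ for grids of arbitrarily small mesh. Coordinate projections send cubes and facets to cubes or facets, so $v$ and $v'$ are thin. Finally, $v'$ is uniformly close to $h\circ\Pi_N\circ v$. \eop

\begin{corollary}\label{sharp}
Fix $n\ge2$ and $1\le p,q<\infty$. The homotopy class of smooth maps extends to a locally constant function on $\A^{p,q}(M,N)$, for all closed $M^n$ and $N$, if and only if
\[
p\ge2\qquad\text{and}\qquad\max(p,2q)\ge n.
\]
With $n=3$, the same condition is necessary and sufficient for the single pair $M=S^3$, $N=S^2$.
\end{corollary}

\pf Under this condition, convergence in $\A^{p,q}$ implies convergence in $\A^{2,n/2}$, so Theorem \ref{main}(b) applies. Examples 1 and 2 cover all other exponents. \eop

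\section{Integrality}\label{integ}

In this section $M$ is oriented and $n=3$. For a $1$-form $z$ on $K$, Whitney's interpolant \cite{Wy} is
\[
Wz=\sum_{i,j}z_{ij}\,t_i\,dt_j,\qquad z_{ij}=\int_{[ij]}z.
\]
On a simplex with a vertex $0$, Stokes' theorem gives
\begin{equation}\label{dW}
dWz=\sum_{i,j}\Big(\int_{[0ij]}dz\Big)\,dt_i\wedge dt_j.
\end{equation}
On a simplex we have $Wz=z$ if $z$ has constant coefficients, and $dWz=dz$ if $dz$ does.

\begin{lemma}\label{whitney}
Let $\zeta\in L^p$ be a $1$-form on $M$ with $d\zeta\in L^{p'}$, where $1<p<\infty$ and $1/p+1/p'=1$. There are two integrable functions such that the following holds for configurations adapted to them, outside a null set. The forms $\zeta^r=\lambda^*W\iota^*\zeta$ are bounded in $L^p$, the $d\zeta^r$ are bounded in $L^{p'}$, and as $r\to0$,
\[
\int\zeta^r\wedge d\zeta^r\to\int\zeta\wedge d\zeta,\qquad
\int\zeta^r\wedge(\iota\lambda)^*B\to\int\zeta\wedge B
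\]
for every smooth $2$-form $B$. The same holds for traces of matrix-valued forms.
\end{lemma}

\pf Suppose first that $\zeta$ is smooth. On each simplex, $\iota^*\zeta$ and $\iota^*d\zeta$ differ from constant forms by $O(r^2)$ and $O(r^3)$ respectively. Thus $\zeta^r=(\iota\lambda)^*\zeta+O(r)$ and $d\zeta^r=(\iota\lambda)^*d\zeta+O(r)$. The maps $\iota\lambda$ are uniformly Lipschitz and have degree one, so the claims follow.

In general, choose smooth $\zeta_k$ with $\|\zeta-\zeta_k\|_p+\|d\zeta-d\zeta_k\|_{p'}\le4^{-k}$. Use the functions $g=\sum2^k|\zeta-\zeta_k|$ and $g'=\sum2^k|d\zeta-d\zeta_k|$. Formula (\ref{dW}) passes to the limit for adapted configurations. Hence $|\zeta^r-\zeta_k^r|\le C2^{-k}\Mx g$ and $|d\zeta^r-d\zeta_k^r|\le C2^{-k}\Mx g'$, uniformly in $r$. The maximal theorem finishes the proof. \eop

\subsection{The invariants of $S^2$-valued maps}

Let $\vp\in\A^{2,3/2}(M,S^2)$, with its class $[\vp]$ from case (R), and let $\psi:M\to S^2$ be smooth. As in \cite{AK}, an {\em intertwining map} is a $\Phi\in W^{1,2}(M,S^3)$ with $\vp=\Phi\psi\Phi^{-1}$. Put
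\[
\zeta=\zeta(\Phi,\psi)=\frac1{2\pi}\langle\Phi^{-1}d\Phi,\psi\rangle,\qquad F=\vp^*\omega.
\]
We call $\Phi$ {\em tame} if $\zeta\in L^3$.

\begin{lemma}\label{CS}
We have $d\zeta=\psi^*\omega-F$. If $\Phi$ is tame, then $\Phi^*\omega_3\in L^1$ and
\[
\int_M\Phi^*\omega_3=\int_M2\zeta\wedge\psi^*\omega-\zeta\wedge d\zeta.
\]
\end{lemma}

\pf On $S^3\times S^2$ let $\hat\zeta=\zeta(q,x)$ and $p=qxq^{-1}$. Locally write $x=\hp(v)$. Then $p=\hp(w)$ with $w=vq^{-1}$, and $\hat\zeta=v^*\theta-w^*\theta$. So $d\hat\zeta=x^*\omega-p^*\omega$, and the form
\[
\Xi=q^*\omega_3-\hat\zeta\wedge(x^*\omega+p^*\omega)
\]
is closed. It vanishes on each slice $S^3\times\{x\}$, because $w^*\omega_3=-q^*\omega_3$ there. Hence $\Xi$ is exact and at most quadratic in $dq$. Smooth maps are dense in $W^{1,2}(M,S^3)$ \cite{BZ}. Approximating $\Phi$ gives both the formula for $d\zeta$ and $\int(\Phi,\psi)^*\Xi=0$. \eop

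In particular, elliptic regularity shows that the gauge-fixed maps of \cite{AK}, for which $\zeta$ is coclosed, are tame.

\begin{theorem}\label{hopf}
Let $\vp\in\A^{2,3/2}(M,S^2)$ and let $\psi$ be smooth. An intertwining map exists if and only if $[\vp]^*\mu=\psi^*\mu$, and then there is a tame one. For every tame $\Phi$ the number
\[
k=\int_M\Phi^*\omega_3
\]
is an integer, and $[\vp]$ is the class of $\Psi\psi\Psi^{-1}$ for any smooth $\Psi:M\to S^3$ of degree $k$.
\end{theorem}

The proof writes $k$ as an average of discrete linking numbers of pairs of fibers. This is modeled on Arnold's interpretation of helicity \cite{ArK}.

\medskip\pf {\em Step 1: an integer at each scale.} Let $\Phi$ be an intertwining map. Take a configuration that is good for $\vp$ and generic for $\Phi$. On $K$ we write $\psi$ for $\psi\circ\iota$, and we set $B=\psi^*\omega$. Lemma \ref{generic} gives smooth approximations $\Phi_j:K^{(2)}\to S^3$. For large $j$, the map $f=\Phi_j\psi\Phi_j^{-1}$ is small and $[\vp]=\ext(f)\circ\lambda$.

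The fibers of $q\mapsto qxq^{-1}$ are circles. So for each extension $v:K\to S^2$ of $f$, the map $\Phi_j$ extends to $\Psi:K\to S^3$ with $v=\Psi\psi\Psi^{-1}$. For the same reason, the class of $\Psi$ depends only on the class of $v$ relative to $K^{(2)}$. Let $k_r=\deg(\Psi\circ\lambda)$ when $v$ is the projection of a thin extension. Then $[\vp]$ is obtained by conjugating $\psi$ by a map of degree $k_r$. In particular, $[\vp]^*\mu=\psi^*\mu$.

Now let $\Phi$ be tame. Steps 2 to 4 show that $k_r\to k$, which proves the last sentence of the theorem. Put $b=1+|F|$. Choose the configurations adapted also to $1+|d\vp|$, to $b$, and to the functions in Lemma \ref{whitney} for $\zeta$. Take $j$ so large that the lengths and areas of $f$, and the edge integrals of $\zeta(\Phi_j,\psi)$, are within $r^4$ of their limits.

\medskip{\em Step 2: averaging.} For a $1$-form $z$ on a simplex let $hz(t)=\sum_it_i\int_{[i,t]}z$; this is part of Dupont's homotopy \cite{Du}. If $z$ is exact, then $z=Wz+d(hz)$. So the form
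\begin{equation}\label{kappa}
\kappa=z-Wz-d(hz),\qquad\text{where }dz=B\text{ on the simplex},
\end{equation}
does not depend on the primitive $z$, and is defined on all of $K$. On each simplex $B$ is $O(r^2)$ in $C^1$ and is constant up to $O(r^3)$. Hence $\lambda^*\kappa$ and $\lambda^*d\kappa$ are $O(r)$. For $1$-forms on $K$ define
\[
I(z,z')=\int_M\lambda^*\big((z+z')\wedge B-z\wedge dz'\big).
\]
This expression is symmetric, and
\begin{equation}\label{vary}
I(z+z'',z')-I(z,z')=\int_M\lambda^*\big(z''\wedge(B-dz')\big).
\end{equation}
Let $\eta=W\zeta(\Phi_j,\psi)+\kappa$. Lemmas \ref{whitney} and \ref{CS} give $I(\eta,\eta)\to k$.

For $y\in S^2$, let $\alpha_y$ be the primitive of $-\omega$ on $S^2\setminus\{y\}$ that is rotationally symmetric about $y$ and vanishes on meridians. Write $dy$ for normalized area. Then $|\alpha_y(y')|\le C/|y-y'|$, and $\int\alpha_y\,dy=0$ by rotation invariance. For $y\notin f(K^{(1)})$ put $\eta_y=\eta-Wf^*\alpha_y$. Since $I$ is affine in each argument,
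\begin{equation}\label{mean}
I(\eta,\eta)=\iint I(\eta_y,\eta_{y'})\,dy\,dy'.
\end{equation}

\medskip{\em Step 3: most pairs give $k_r$.} Let $K_y$ be the subcomplex of simplices $\sigma$ with $y\notin f(\sigma^{(2)})$. Call a pair $y,y'\notin f(K^{(1)})$ {\em separated} if $K=K_y\cup K_{y'}$. We claim that $I(\eta_y,\eta_{y'})=k_r$ for such a pair.

Assign to $\sigma$ the sphere with $y$ removed if $\sigma\subset K_y$, and with $y'$ removed if $\sigma\subset K_{y'}$. The carrier principle gives an extension $v$ of $f$ with $y\notin v(K_y)$ and $y'\notin v(K_{y'})$. By Remark \ref{nonsurj}, its lift $\Psi$ computes $k_r$. After a small perturbation relative to $K^{(2)}$, we may assume that $\Psi$ and $v$ are smooth. Let $z=\zeta(\Psi,\psi)$. Then $B-dz=v^*\omega$, and $I(z,z)=k_r$ by Lemma \ref{CS}.

Choose a smooth form $\alpha$ on $S^2$ that equals $\alpha_y$ near $v(K_y)$, and set $z_y=z-v^*\alpha$. Define $z_{y'}$ in the same way. All $3$-forms on $S^2$ vanish, so two applications of (\ref{vary}) give $I(z_y,z_{y'})=k_r$.

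We have $\eta_y=Wz_y+\kappa$, and $dz_y=B$ on $K_y$. By (\ref{kappa}), the three forms
\[
z_y-\eta_y-d(hz_y),\qquad B-dz_y,\qquad B-d\eta_y
\]
vanish on $K_y$. The corresponding forms for $y'$ vanish on $K_{y'}$. Exact forms $z''$ contribute nothing to (\ref{vary}), and $K=K_y\cup K_{y'}$. Therefore
\[
I(z_y,z_{y'})=I(\eta_y,z_{y'})=I(\eta_y,\eta_{y'}),
\]
which proves the claim.

\medskip{\em Step 4: the other pairs are negligible.} The set $S_r$ of pairs that are not separated satisfies
\[
|S_r|\le\sum_\sigma|f(\sigma^{(2)})|^2\le C\sup_M(r^2b_r)^{1/2}\int_M(\Mx b)^{3/2}\longrightarrow0.
\]
From here on we identify forms on $K$ with their pull-backs by $\lambda$. Minkowski's inequality bounds the $L^{3/2}(dy)$ norm of $\int_ef^*\alpha_y$ by a constant times the length of $f|_e$. Thus the function $y\mapsto\|\eta_y\|_{L^1(M)}$ is bounded in $L^{3/2}(dy)$, uniformly in $r$. Also
\[
\int_{\partial\tau}f^*\alpha_y=\deg(f|_\tau,y)-\int_\tau f^*\omega
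\]
for each triangle $\tau$. The area formula and (\ref{dW}) then give $\int|d\eta_y(x)|\,dy\le C\Mx b(x)$.

By Hodge theory, $\int\eta_y\wedge d\eta_{y'}=\int(d^*\Delta^{-1}d\eta_y)\wedge d\eta_{y'}$. The kernel of $d^*\Delta^{-1}$ is smooth off the diagonal and is $O(|x-x'|^{-2})$. Cut it off at distance $s$, and integrate by parts in the smooth part. This gives
\[
|I(\eta_y,\eta_{y'})|\le C_s(1+\|\eta_y\|_1)(1+\|\eta_{y'}\|_1)
+C\iint_{|x-x'|<s}\frac{|d\eta_y(x)|\,|d\eta_{y'}(x')|}{|x-x'|^2}.
\]
Consequently,
\[
\iint_{S_r}|I(\eta_y,\eta_{y'})|\le C_s|S_r|^{1/3}+C\iint_{|x-x'|<s}\frac{\Mx b(x)\,\Mx b(x')}{|x-x'|^2}.
\]
Since $\Mx b\in L^{3/2}$, the last integrand is in $L^1(M\times M)$ by the Hardy--Littlewood--Sobolev inequality. Let $r\to0$ and then $s\to0$. Equation (\ref{mean}) yields $(1-|S_r|)k_r\to k$, and so $k_r\to k$.

\medskip{\em Step 5: existence.} We first show that $dF=0$. In a coordinate chart, the convolution of $dF$ with the indicator of $B(0,r)$ is $n_r(x)=\int_{\partial B(x,r)}F$. For almost every $x$ this is the degree of a $W^{1,2}$ map between $2$-spheres, and hence an integer. Let $F'$ be the part of $F$ where $|F|>\Lambda$. For small $r$, the rest of $F$ contributes at most $1/2$ to $n_r$, so
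\[
|n_r(x)|\le|n_r(x)|^{3/2}\le Cr\int_{\partial B(x,r)}|F'|^{3/2}.
\]
Therefore $\limsup r^{-3}\|n_r\|_1\le C\int|F'|^{3/2}$. Letting $\Lambda\to\infty$ gives $dF=0$.

Write $F=d\xi+F_0$ with $\xi\in W^{1,3/2}\subset L^3$ and $F_0$ smooth. Cover $M$ by coordinate cubes, and on each cube let $\xi_p$ be $\xi$ plus a smooth primitive of $F_0$. We now use the local construction of \cite{AK}. The $L^2$ form $A_p=\frac12\vp^{-1}d\vp+2\pi\vp\,\xi_p$ satisfies
\[
dA_p=-\tfrac14d\vp\wedge d\vp+2\pi\,d\vp\wedge\xi_p=-A_p\wedge A_p,
\]
where the products are quaternionic. A distributionally flat $L^2$ connection on a cube equals $w_p^{-1}dw_p$ for some $w_p\in W^{1,2}$ with values in the group \cite[Lemma 3]{AK1}. Since $d\vp+[A_p,\vp]=0$, the map $w_p\vp w_p^{-1}$ is constant, and we may normalize it to be ${\bf i}$. Thus $\hp\circ w_p=\vp$ and $w_p^*\theta=\xi_p$.

The circle-valued functions $w_pw_q^{-1}$ have logarithmic derivatives $2\pi{\bf i}(\xi_p-\xi_q)$, so they form a smooth cocycle. Every circle bundle on a $3$-manifold is induced from the Hopf bundle. Hence there is a smooth $\psi_0:M\to S^2$ with smooth local lifts $v_p$ such that $v_pv_q^{-1}=w_pw_q^{-1}$. The maps $w_p^{-1}v_p$ glue to a map $\Phi_0$ intertwining $\vp$ and $\psi_0$. It is tame, because $\zeta=v_p^*\theta-\xi_p$.

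By Step 1, $\psi_0^*\mu=[\vp]^*\mu$. If this class equals $\psi^*\mu$, then $\psi_0=\Psi_0\psi\Psi_0^{-1}$ with $\Psi_0$ smooth, and $\Phi_0\Psi_0$ is a tame map intertwining $\vp$ and $\psi$. \eop

\begin{remark}
For finite energy maps, Theorem \ref{hopf} shows that the primary and secondary invariants of \cite{AK} are those of $[\vp]$. Taking $\psi={\bf i}$ shows that the Hopf integral of every $\vp\in\A^{2,3/2}(S^3,S^2)$, computed with any primitive $\xi\in L^3$, is the Hopf invariant of $[\vp]$. By stereographic projection this includes maps on $\R^3$ with $d\vp\in L^2$ and $\vp^*\omega\in L^{3/2}$. Examples 2 and 3 show that integrality fails if either exponent is lowered.
\end{remark}

\subsection{Maps into Lie groups}

\begin{theorem}\label{lie}
Let $G$ be a compact connected Lie group, and let $u\in W^{1,2}(M,G)$ satisfy $u^{-1}du\wedge u^{-1}du\in L^2$. Let $v$ be a smooth map in the class $[u]$ of case {\rm(H)}. In every finite-dimensional unitary representation of $G$,
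\[
\frac1{24\pi^2}\int_M\tr(u^{-1}du)^3=\frac1{24\pi^2}\int_M\tr(v^{-1}dv)^3\in\mathbb Z.
\]
\end{theorem}

We read the charge as a Chern number in one more dimension, as Atiyah and Manton do \cite{AM}. The bundle is built from an almost idempotent matrix, as in the theory of almost flat bundles \cite{CGM}.

\medskip\pf Work in the given representation, and let $A=du\,u^{-1}$, so that $dA=A\wedge A\in L^2$. Choose good configurations adapted to $g=1+|du|$, to $g'=1+|u^*\Omega|$, and to the functions in Lemma \ref{whitney} for $A$. Put $\alpha=rg_r$ and $\beta=r^2g'_r$. Then $\sup\beta\to0$. Let $f$ be a smooth approximation of $u\circ\iota$ on $K^{(2)}$ that computes $[u]$, and whose edge and triangle integrals are within $r^4$ of their limits. Let $U_{ij}(s)$ be its transports, and let $w=\lambda^*W(df\,f^{-1})$. On the simplex carrying $\lambda(x)$, we have $|\partial_sU_{ij}|\le C\alpha(x)$, and the defects (\ref{defect}) are at most $C\beta(x)$.

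On $[0,1]\times M$ consider the Hermitian block matrix $Q=(\chi_i\chi_jU_{ij})$. Since $Q^2-Q=O(\beta)$, its spectral projection $P$ for the eigenvalues near $1$ is smooth. Let $R$ be the curvature of the connection $P\,d$ on the range of $P$. The columns $\Psi_0=(\chi_i1)$ and $\Psi_1=(\chi_if(i))$ are parallel trivializations at $s=0$ and $s=1$.

Take a frame $(g_i)$ with error $O(\sup\beta)$. Applying $P$ to the column $(\chi_ig_i)$ trivializes the bundle everywhere. This trivialization equals $\Psi_0$ at $s=0$. By (\ref{glue}), at $s=1$ it is close to $\Psi_1v^{-1}$ for a smooth representative $v$ of $[u]$. So there is a smooth unitary trivialization with exactly these end values. In it, the connection form is $0$ at one end and $-dv\,v^{-1}$ at the other. The Chern--Simons formula gives
\begin{equation}\label{chern}
\int_{[0,1]\times M}\tr R\wedge R=\frac13\int_M\tr(dv\,v^{-1})^3.
\end{equation}

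To estimate $R$ at $(s_0,x)$, pick an index $0$ with $\chi_0(x)\ne0$. Conjugate $Q$ by the constant block diagonal matrix with entries $U_{0i}(s_0)$. Indices with $\chi_i(x)=0$ play no role, since $d\chi_i(x)=0$ for them. The transports become $\exp Z_{ij}(s)$, where $Z_{ij}=-Z_{ji}$ is skew-Hermitian. At $s_0$ we have $|Z|\le C\beta$ and $|\partial_sZ|\le C\alpha$.

To first order in $Z$, the unitary trivialization obtained from $P\Psi_0$ has entries $\chi_i(1+\sum_j\lambda_jZ_{ij})$, and its connection form is $\sum Z_{ij}\lambda_i\,d\lambda_j$. Write $R=ds\wedge X+Y$. Since $P$ is a smooth function of $(\chi,Z)$,
\begin{align*}
X&=\sum\partial_sZ_{ij}\,\lambda_i\,d\lambda_j+O(|Z|\,|\partial_sZ|/r),\\
Y&=\sum Z_{ij}\,d\lambda_i\wedge d\lambda_j+O(|Z|^2/r^2).
\end{align*}
In particular $|\tr R\wedge R|\le C\alpha\beta/r^3$. By (\ref{dW}), $\tr w\wedge dw$ obeys the same bound.

Where $\alpha\le1$ we can be more precise. The holonomy around a triangle is $1+sJ_1+s^2J_2+O(\alpha^3)$, where $J_1=\oint df\,f^{-1}$ and $J_2=O(\alpha^2)$. It equals $1$ at $s=1$. So $J_1=O(\alpha^2)$, and the holonomy is $1+(s-s^2)J_1+O(\alpha^3)$. Also $\partial_sZ_{ij}=-\int_{[ij]}df\,f^{-1}+O(\alpha^2)$. Hence
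\[
X=-w+O(\alpha^2/r),\qquad Y=-(s-s^2)\,dw+O(\alpha^3/r^2).
\]
Now $\tr R\wedge R=2\,ds\wedge\tr X\wedge Y$ and $2\int_0^1(s-s^2)\,ds=1/3$. Thus the left side of (\ref{chern}) differs from $\frac13\int\tr w\wedge dw$ by at most
\[
C\int_Mr^{-3}\min(\alpha\beta,\alpha^4)+C\int_{\{\alpha>1\}}r^{-3}\alpha\beta.
\]
Both integrands are bounded by $C\Mx g\,\Mx g'\in L^1$. Both tend to zero almost everywhere, since $\alpha\le Cr\Mx g$. Finally, Lemma \ref{whitney} gives $\int\tr w\wedge dw\to\int\tr A\wedge dA=\int\tr A^3$. \eop

\section{Smooth approximation}\label{smooth}

We return to case (R). The division of the domain into good and bad cells follows Bethuel \cite{Be}. The difficulty is to fill a bad cell whose boundary has a long image of small area. Coning in the target creates too much area, and we replace it by two filling lemmas. For approximation of nonlinear expressions by continuous Sobolev maps, see Haj{\l}asz and Mal\'y \cite{HM}.

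\subsection{Filling discs and balls}

The first lemma uses repeated short cuts, a device familiar from work on quadratic isoperimetric inequalities \cite{Pa}.

\begin{lemma}\label{disc}
Let $f$ be a piecewise smooth map of a triangulated disc into $\R^m$, with boundary length less than $\ell$ and area less than $a$, where $a\le\ell^2$. Every $C_0\ell$-Lipschitz parametrization of its boundary curve by $\partial[0,1]^2$ extends to a Lipschitz map $w$ on $[0,1]^2$ with
\begin{equation}\label{fill}
\int|dw|^2\le C\ell^2,\qquad|dw\wedge dw|\le Ca\quad\text{a.e.}
\end{equation}
The image of $w$ lies within $C\sqrt a$ of the image of $f$. It is covered by balls of radii $r_i\ge a^3/\ell^5$ with $\sum r_i^2\le Ca$. Here $C=C(m,C_0)$.
\end{lemma}

\pf Two $C\ell$-Lipschitz parametrizations of the same oriented loop can be joined by interpolating their arclength parameters linearly. Across a collar of width $\eta$, this gives a map of rank at most one with Lipschitz constant $C\ell/\eta$. So it suffices to treat one boundary parametrization. We may also append to $f$ a small multiple of a planar embedding of the disc, and project the extra coordinates away at the end. Then $f$ induces a piecewise smooth Riemannian metric.

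We cut the disc recursively. A piece $\Delta$ has perimeter $\ell_\Delta$, area $a_\Delta$, a weight $\nu_\Delta$, and mass $\mu_\Delta=a_\Delta+a\nu_\Delta$. The whole disc has weight $1$. A piece is {\em final} if $\ell_\Delta^2\le10^4\mu_\Delta$.

If $\Delta$ is not final, divide its boundary into four arcs of equal length. Besicovitch's inequality \cite[\S5.6]{BBI} says that the product of the two distances between opposite arcs is at most $a_\Delta$. So two opposite arcs are joined by a simple polygonal cross-cut of length at most $2\sqrt{a_\Delta}\le\ell_\Delta/50$. The perimeters of the two new pieces satisfy
\[
\ell_1^2+\ell_2^2\le(0.77^2+0.27^2)\,\ell_\Delta^2\le\tfrac23\ell_\Delta^2.
\]
Split the weight in the ratio $\ell_1^2:\ell_2^2$. Mass is then additive, and at depth $k$,
\begin{equation}\label{decay}
\ell_\Delta^2\le(2/3)^k\nu_\Delta\ell^2.
\end{equation}
Put $T=\ell/\sqrt a$. The process has stopped once $(2/3)^kT^2\le1$, so there are at most $CT^4$ pieces in all.

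Next we assign a rectangle $R_\Delta$ to each piece, starting with the unit square. Let $\eta_k=(k+10)^{-2}$. If $\Delta$ has depth $k$ and is not final, identify $R_\Delta$ affinely with $[0,1]^2$, with the longer side horizontal. Place the two new rectangles side by side, with margins and gap $\eta_k$, height $1-2\eta_k$, and widths $\eta_k+(1-5\eta_k)\mu_j/\mu_\Delta$ for $j=1,2$. By induction, rectangles at depth $k$ have aspect ratio at most $1/\eta_k$. Since $\prod(1-7\eta_k)>0$, we also have $|R_\Delta|\ge c\mu_\Delta/a$.

Map $\partial R_\Delta$ to the curve $f|_{\partial\Delta}$ at constant speed. If $\Delta$ is not final, the center line of the margins and gap is a graph with three arcs. Map these at constant speed to the images of the cut and of the two boundary arcs. Fill the three remaining collars as above. The resulting map has rank at most one and Dirichlet integral at most $C\ell_\Delta^2\eta_k^{-3}$.

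If $\Delta$ is final, fill $R_\Delta$ by coning to a point of the boundary curve. The Dirichlet integral obeys the same bound, and the Jacobian is at most $C\ell_\Delta^2/|R_\Delta|\le Ca$. The weights at each depth add up to at most one. Summing with the help of (\ref{decay}) proves (\ref{fill}).

Each cone lies in a ball of radius $\ell_\Delta$ centered on the image of $f$, and $\sum\ell_\Delta^2\le Ca$ over the final pieces. The rest of the image lies on $CT^4$ curves of length at most $\ell$. These are covered by $CT^{10}$ balls of radius $\sqrt a\,T^{-5}=a^3/\ell^5$. Enlarging the smaller cone balls to this radius preserves the bound on $\sum r_i^2$. \eop

In dimension three the integral of $|dw\wedge dw|^{3/2}$ is conformally invariant. This allows a homotopy to be run slowly along a long neck.

\begin{lemma}\label{ball}
Let $0<\rho\le\sqrt a\le\ell$. Let $w:S^2\to\R^m$ be a Lipschitz map satisfying (\ref{fill}), whose image is covered by balls of radii $r_i\ge\rho$ with $\sum r_i^2\le Ca$. Then $w$ has a Lipschitz extension $U$ to the unit ball, with image within $C'\sqrt a$ of $w(S^2)$, such that
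\[
\int|dU|^2\le C'\ell^2,\qquad
\int|dU\wedge dU|^{3/2}\le C'\Big(a\ell+a^{3/2}\log\frac{\sqrt a}{\rho}\Big).
\]
\end{lemma}

\pf Take a randomly translated grid of mesh $\delta=C_1\sqrt a$. For $y\in\R^m$, consider the distance to the grid in each of the $m$ coordinates, and let $d_1(y)\le d_2(y)$ be the two smallest. The function $d_2$ is $1$-Lipschitz, and the probability that $d_2(y)\le s$ is at most $Cs^2/\delta^2$. If $C_1$ is large, then with probability at least $1/2$ we have $d_2\ge2r_i$ at the center of every covering ball. In that case $d_2\ge\rho$ on $w(S^2)$.

Let $\Theta=\delta/(d_2\circ w)$. The same probability bound gives ${\bf E}\,\Theta^{3/2}\le C$ at each point. We can therefore fix a grid with
\[
\Theta\le\delta/\rho,\qquad\int_{S^2}\Theta^{3/2}(1+|dw|/\ell)^{3/2}\le C.
\]

For $y$ in the grid cube with center $c$, put $P(y)=c+\frac\delta2(1-d_1/d_2)\,\nu$, where $\nu$ is the outer normal of a nearest facet. On $\{d_2>0\}$ this is a continuous, piecewise smooth map into the dual graph of the grid. It has rank at most one, and it satisfies $|P(y)-y|\le C\delta$ and $|dP|\le C\delta/d_2$. Let $w_s=(1-s)w+sP\circ w$. Because $dP$ has rank at most one, the minors of $w_s$ contain only one factor of $\Theta$:
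\[
|dw_s|\le C\Theta|dw|,\qquad|dw_s\wedge dw_s|\le C\Theta a,\qquad|\partial_sw_s|\le C\delta.
\]

Write points of the ball as $e^{-t}\vartheta$ with $\vartheta\in S^2$. Let $t_0=2\log(\delta/\rho)$ and $T=\ell/\sqrt a$. Set $U=w$ for $t\le t_0$, set $U=w_{(t-t_0)/T}$ for $t_0\le t\le t_0+T$, and set $U=w_1$ afterwards. The map $w_1$ lifts to the tree that covers the graph, so it has a Lipschitz null-homotopy within its own image. Insert this in a central ball so small that its Dirichlet integral is at most $\ell^2$. For $t\ge t_0+T$ the minors vanish.

Computing on the cylinder and using $\delta\ell/T=C_1a$, we get
\[
\int|dU\wedge dU|^{3/2}\le Ct_0a^{3/2}+CT\int_{S^2}\Theta^{3/2}\Big(a+\frac{\delta|dw|}T\Big)^{3/2}\le C(t_0+T)a^{3/2}.
\]
On the cylinder the Dirichlet integral carries the weight $e^{-t}$. It is therefore at most $C\ell^2+Ce^{-t_0}(\delta/\rho)^2\ell^2+C\delta^2\le C\ell^2$. \eop

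\subsection{The approximation theorem}

\begin{theorem}\label{approx}
Let $N$ be any closed manifold and let $u\in\A^{2,2}(M,N)$. If $n=3$, then $u$ is the limit in $\A^{2,3/2}$ of smooth maps in the class $[u]$. If $n=2$, it is the limit of such maps in $\A^{2,2}$.
\end{theorem}

\pf For a sequence $r\to0$, take rectilinear complexes $K\subset\R^l$ with vertices on $M$ and uniformly nondegenerate simplices of size $r$, such that $\Pi_M:K\to M$ is a homeomorphism. Secant approximations to regular subdivisions of a smooth triangulation have these properties \cite[\S9]{Mu}. Move the vertices independently within balls of radius $cr$ in $M$. For small $c$ this changes the parametrization of $M$ by a small Lipschitz perturbation of the identity. The resulting maps $\iota:K\to M$ are therefore uniformly bilipschitz triangulations. Estimate (\ref{avg}) and Lemmas \ref{generic} and \ref{select} apply to them.

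Let $L=1+|du|+|du\wedge du|\in L^2$. Choose smooth $u^k:M\to\R^m$ with $\|u-u^k\|_{W^{1,2}}\le4^{-k}$. Take $\iota$ generic, and adapted to $L$ and to $g=\sum2^k(|u-u^k|+|du-du^k|)$. Let $I_r$ denote piecewise affine interpolation of vertex values. Then $I_r(u-u^k)$ and its gradient are bounded by $C2^{-k}\Mx g$, while $I_ru^k\to u^k$ in $W^{1,\infty}$. So $I_ru\to u$ in $W^{1,2}$.

Choose a smooth $f:K^{(2)}\to N$ whose vertex values, lengths and areas are within $r^4$ of those of $u\circ\iota$. Then $I_rf\to u$ in $W^{1,2}$ as well. For each $n$-simplex $\sigma$, let $L_\sigma$ be the mean of $L$ over a ball of radius $Cr$ around it. On the edges and triangles of $\sigma$, the map $f$ has lengths at most $CrL_\sigma$ and areas at most $Cr^2L_\sigma$.

Fix $\Lambda>1$ such that $\{L=\Lambda\}$ is a null set. Call $\sigma$ {\em quiet} if $L_\sigma\le\Lambda$, and {\em wild} otherwise. For a wild simplex, put $\hat L_\sigma=L_\sigma+\Lambda^2$ if it touches a quiet one, and $\hat L_\sigma=L_\sigma$ if it does not. By Lebesgue's differentiation theorem, for almost every $x$ and all small $r$ the simplices within $Cr$ of $x$ are all quiet or all wild, according as $L(x)<\Lambda$ or $L(x)>\Lambda$. Dominated convergence gives
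\begin{equation}\label{wild}
\sum_{\sigma\ \rm wild}|\iota(\sigma)|\,\hat L_\sigma^2\longrightarrow\int_{\{L>\Lambda\}}L^2.
\end{equation}

We now build a Lipschitz map $w:M\to\R^m$. On closed quiet simplices let $w=I_rf$. On the remaining edges let $w$ be $f$, reparametrized at constant speed. The boundary loop of a remaining triangle $\tau$ spans a piecewise smooth disc. This disc consists of $f|_\tau$ and of the linear homotopies from $f$ to its chord along those edges that belong to quiet simplices. Each such homotopy has area at most $C\Lambda^2r^2$. Let $a_\tau$ be the area of the disc plus $r^2$, and let $\ell_\tau$ be its boundary length plus $\sqrt{a_\tau}$. For each wild $\sigma\supset\tau$,
\[
r^2\le a_\tau\le Cr^2\hat L_\sigma,\qquad\ell_\tau\le Cr\hat L_\sigma.
\]
Fill $\tau$ by Lemma \ref{disc}. If $n=2$ this completes the construction, and rescaling gives
\[
\int_\sigma|dw|^2+|dw\wedge dw|^2\le Cr^2\hat L_\sigma^2.
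\]

If $n=3$, fill each wild tetrahedron by Lemma \ref{ball}, with $a=Cr^2\hat L_\sigma$, $\ell=Cr\hat L_\sigma$ and $\rho=r(C\hat L_\sigma)^{-5}$. A face shared with a quiet simplex is affine with image of diameter at most $C\Lambda r$, so it also meets the hypotheses. Rescaling gives
\[
\int_\sigma|dw|^2+|dw\wedge dw|^{3/2}\le Cr^3\big(\hat L_\sigma^2+\hat L_\sigma^{3/2}\log(C\hat L_\sigma)\big)\le Cr^3\hat L_\sigma^2.
\]
None of these constants depends on $\Lambda$.

The distance from the image of $w$ to $N$ is at most $Cr\max_\sigma(\Lambda+L_\sigma^{1/2})$. This tends to zero, because $L_\sigma\le Cr^{-n/2}\|L\|_2$. So $\Pi_N\circ w$ is defined, and it obeys the same bounds. On the quiet simplices its gradient is bounded by $C\Lambda$, and the differences of its values and gradient from those of $u$ tend to zero in measure. Their contribution to the distance from $u$ therefore tends to zero. By (\ref{wild}), the contribution of the wild simplices becomes arbitrarily small if we let first $r\to0$ and then $\Lambda\to\infty$.

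Finally, Lipschitz maps into $N$ are limits of smooth maps in $W^{1,4}$. By Theorem \ref{main}, the resulting smooth maps eventually lie in $[u]$. \eop

\section{Conclusion and applications}\label{concl}

By Theorem \ref{approx}, properties (a) and (b) of Theorem \ref{main} determine $[u]$ uniquely for every map of finite energy (\ref{energy}) on a $3$-manifold. We can now return to the variational problem.

\begin{proposition}
Let $q>n/2$. In either case {\rm(R)} or {\rm(H)}, and for any Riemannian metric on $N$ in the first term, the functional
\[
E_q(u)=\int_M|du|^2+|u^*\Omega|^q
\]
attains its minimum on $\{u:\ E_q(u)<\infty,\ [u]=\gamma\}$ for every $\gamma\in[M,N]$. Only finitely many classes contain maps with energy below a given bound.
\end{proposition}

\pf The set contains the smooth maps in $\gamma$. A sequence of bounded energy has a subsequence $u_k$ that converges to some $u$, weakly in $W^{1,2}$ and almost everywhere.

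In both cases $\Omega=S\,d\vartheta$, where $\vartheta$ is a smooth $1$-form and $S$ is a smooth invertible matrix function on $N$; in case (H) this is (\ref{MC}). The forms $u_k^*d\vartheta=d(u_k^*\vartheta)$ converge to $u^*d\vartheta$ as distributions and are bounded in $L^q$. Hence $u_k^*\Omega\rightharpoonup u^*\Omega$ in $L^q$, and $E_q(u)\le\liminf E_q(u_k)$.

H\"older's inequality gives $\mm_{u_k}(\rho)\le C\rho^{2-n/q}$. By Theorem \ref{main}(b), $[u_k]=[u]$ for large $k$. Both assertions follow. \eop

For $n=3$ and $q=2$ this covers the energy (\ref{energy}) with any closed target, including classes that no differential form detects. It also solves the minimization problem of \cite{K} for all compact homogeneous spaces, among all maps of finite energy.

The construction also has a consequence for smooth maps. Gromov proved that a map from $S^n$ to a sphere of dimension at least two is null-homotopic if $du\wedge du$ is small in $L^q$ for some $q>n-1$; see \cite{Gr} and the account in \cite{Gu1}. The exponent can be lowered to $n/2$, which is optimal by Example 1.

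\begin{corollary}
There is $\ve=\ve(M,N)>0$ such that every smooth $u:M\to N$ with $\|du\wedge du\|_{L^{n/2}}<\ve$ is homotopic to a map that factors through a graph. If $M$ is simply connected, then $u$ is null-homotopic.
\end{corollary}

\pf Condition (\ref{scale}) holds at the fixed scale $r_0$, and we can choose a good configuration for which all of $K^{(2)}$ has image area at most $C\ve$. A single grid $\Gamma$ then serves for every simplex. So $[u]$ factors through $X(\Gamma)$, which is homotopy equivalent to a graph. \eop

Two approximation questions are not settled here. The first is whether the minors in Theorem \ref{approx} can be made to converge in $L^2$ when $n=3$. This would show that the minimum of $E$ in each class equals its infimum over smooth maps. The second is whether an approximation theorem holds when only the commutator term of case (H) is controlled.

\end{document}
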